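\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sinc}{sinc}

\title{On non-uniqueness in the Calder\'on problem on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

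\begin{document}

\begin{abstract}
In this article we show that uniqueness fails in the Calder\'on problem for the sub-Laplacian on the three-dimensional Heisenberg group, even for full boundary data and smooth, real coefficients. First, on every bounded domain we construct a family of small, smooth, compactly supported potentials which share one Dirichlet-to-Neumann map and which can be prescribed freely on an open subset. Secondly, we obtain distinct smooth conductivities, arbitrarily close to one, with the same Dirichlet-to-Neumann map. This answers a question left open by Dairbekov. The main step shows that a small smooth potential in a thin shell makes the products of a large finite family of solutions linearly independent, with a subexponential constant. A Newton iteration in nested shells then removes any small discrepancy in the data.
\end{abstract}

\maketitle

\section{Introduction}

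Calder\'on's problem \cite{C80} asks whether the coefficients of an equation in a bounded domain are determined by the Cauchy data of its solutions. For the Laplacian with a smooth potential the answer is positive in every dimension $n\ge2$ \cite{SU87,B08}. Much less is known for subelliptic operators, which describe media that conduct only along a bracket generating family of directions. Their Dirichlet problems are well-posed, their solutions are smooth and the maximum principle holds, so that the inverse problem can be posed exactly as in the elliptic case. In this article we study the basic example, the sub-Laplacian on the first Heisenberg group, and show that the answer changes.

\subsection{The setting}
We write the points of the Heisenberg group $\He=\He^1$ as $(z,t)\in\C\times\R$ with $z=y_1+iy_2$, and set
\[
\nabla_H=(\p_{y_1}+2y_2\p_t,\ \p_{y_2}-2y_1\p_t),\qquad \cL=\nabla_H\cdot\nabla_H .
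\]
Let $\Omega\subset\He$ be bounded, open and non-empty. Let $S^{1,2}(\Omega)$ be the space of all $u\in L^2(\Omega)$ with $\nabla_Hu\in L^2(\Omega)$, and let $S^{1,2}_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in it. For a real potential $q\in L^\infty(\Omega)$ and a uniformly positive conductivity $\gamma\in L^\infty(\Omega)$ we consider
\begin{equation}\label{eq:main}
(-\cL+q)u=0\ \text{ in }\Omega\qquad\text{and}\qquad \nabla_H\cdot(\gamma\nabla_Hu)=0\ \text{ in }\Omega .
\end{equation}
Boundary data are elements of $S^{1,2}(\Omega)/S^{1,2}_0(\Omega)$. If zero is not a Dirichlet eigenvalue, the Dirichlet-to-Neumann maps are defined by
\[
\langle\Lambda_qf,g\rangle=\int_\Omega\nabla_Hu_f\cdot\nabla_Hg+qu_fg,\qquad
\langle\Lambda^{\rm c}_\gamma f,g\rangle=\int_\Omega\gamma\,\nabla_Hu_f\cdot\nabla_Hg,
\]
where $u_f$ solves the respective equation with data $f$. We address two questions.
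\begin{itemize}
\item[(Q1)] Does $\Lambda_q$ determine $q$? Is this true at least for small potentials in $C_c^\infty(\Omega)$?
\item[(Q2)] Does $\Lambda^{\rm c}_\gamma$ determine a smooth conductivity $\gamma$?
\end{itemize}
Both problems were studied by Dairbekov \cite{D26a}, who proved uniqueness in several special classes. Uniqueness for general potentials is stated as an open problem in \cite{D26a,D26b}.

\subsection{Main results}
The answer to (Q1) is negative. In fact, the data carry no information on the potential in an open subset of $\Omega$.

\begin{thm}\label{thm:pot}
Let $\Omega\subset\He^1$ be bounded, open and non-empty, let $m\in\N$ and $\varepsilon>0$. There are a non-empty open set $U\Subset\Omega$ and $\varepsilon'>0$ such that to every real $p\in C_c^\infty(U)$ with $\|p\|_{L^\infty}\le\varepsilon'$ one can assign a real $q_p\in C_c^\infty(\Omega)$ with the following properties:
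\begin{itemize}
\item[(i)] $q_p=p$ in $U$ and $\|q_p-p\|_{C^m}\le\varepsilon$;
\item[(ii)] $-\cL+q_p$ is coercive on $S_0^{1,2}(\Omega)$;
\item[(iii)] the map $\Lambda_{q_p}$ does not depend on $p$.
\end{itemize}
\end{thm}

The same construction answers (Q2).

\begin{thm}\label{thm:cond}
Let $\Omega$, $m$, $\varepsilon$ be as in Theorem \ref{thm:pot}. There are positive $\gamma_1,\gamma_2\in C^\infty(\overline\Omega)$ with $\|\gamma_j-1\|_{C^m(\overline\Omega)}\le\varepsilon$ and $0\ne\gamma_1-\gamma_2\in C_c^\infty(\Omega)$ such that $\Lambda^{\rm c}_{\gamma_1}=\Lambda^{\rm c}_{\gamma_2}$.
\end{thm}

\begin{rmk}
The proof uses a torus action whose generic orbits are hypersurfaces, and is therefore restricted to $\He^1$. We make no claim on $\He^n$ for $n\ge2$. We also do not claim that the common map in Theorem \ref{thm:pot} is that of the zero potential.
\end{rmk}

Let us outline the argument. The Cayley transform moves the problem to a solid torus in the three-sphere, where the variables separate. Consider the solutions generated by incoming Fourier modes of frequency at most $K$. In Proposition \ref{prop:key} we place a small smooth potential in a thin shell so that the pairwise products of these solutions become linearly independent, with a constant of size $\exp(K^{0.997})$. By duality, any small change of the corresponding block of the data can then be produced, to first order, by a further potential in the shell. Modes of higher frequency are damped by the factor $\exp(-cK/(\log K)^4)$ before they reach the shell. This gain outweighs the subexponential loss, and a Newton iteration converges.

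The subelliptic nature of the equation enters in Lemma \ref{lem:pole}. At frequencies close to the characteristic cone, a superpolynomially weak potential creates poles of the separated Green's function whose distance from the real frequencies is only about the square root of the frequency. From these poles we build a filter which isolates a single Fourier mode.

\subsection{Relation to the literature}
The closest work is \cite{D26a}. There it is shown, on all $\He^n$, that the linearization at $q=0$ is injective and that $\Lambda_q$ determines the boundary jet of a smooth potential. Uniqueness is proved for potentials which do not depend on $t$, for ordered potentials, and under quasianalyticity or monotonicity assumptions in one direction. Most of these results have counterparts for conductivities. By Theorems \ref{thm:pot} and \ref{thm:cond}, such assumptions cannot be replaced by smoothness and smallness. In particular, injectivity of the linearization does not yield local uniqueness. For $(-\cL)^s+q$ with $s\in(0,1)$ and exterior data, uniqueness does hold \cite{D26b}, by the Runge approximation method of \cite{GSU20}.

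The elliptic picture is different. Uniqueness up to diffeomorphisms for smooth Riemannian metrics has been announced in \cite{O26a}. The counterexample announced in \cite{O26b} concerns scalar conductivities which are only bounded and measurable.

Bahouri \cite{B86} proved that unique continuation fails for $-\cL+q$ with suitable smooth potentials. That result concerns a single solution, whereas we have to match the Cauchy data of all solutions, and we do not use it. Lemma \ref{lem:pole} is a version of an effect known for magnetic Schr\"odinger operators, for which a non-analytic potential can destroy Gaussian decay, see Shklovskii \cite{S82} and Erd\H{o}s \cite{E96}. The use of quadratic convergence to absorb growing losses is the classical device of Kolmogorov, Nash and Moser, see \cite{M61}.

\subsection{Organization of the article}
Section \ref{sec:not} contains notation and elementary estimates. In Section \ref{sec:poles} we construct the poles and the filter. In Section \ref{sec:prod} we prove the independence of products. Section \ref{sec:iter} carries out the iteration and proves Theorems \ref{thm:pot} and \ref{thm:cond}.

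\section{Notation and Preliminary Results}\label{sec:not}

The letters $c,C$ denote positive absolute constants, and $C_m$ may depend on $m$. We write $A\asymp B$ if $cB\le A\le CB$. For frequencies and angles in $\C^2$, $|\cdot|$ is the maximum norm.

\subsection{The sphere}
On the unit sphere $\Sp\subset\C^2$ we use the coordinates $(x,\theta)\in\R\times(\R/2\pi\Z)^2$ given by
\[
X=\big(\sqrt{1-s}\,e^{i\theta_1},\ \sqrt s\,e^{i(\theta_1+\theta_2)}\big),\qquad s=s(x)=\frac1{1+e^{-2x}},\qquad \varrho=s(1-s)=\frac{s'}2 .
\]
The values $x=\pm\infty$ correspond to two circles, and the surface measure is $dX=\varrho\,dx\,d\theta$. We write $\Sigma_r=\{x=r\}$ and $D_r=\{-\infty\le x\le r\}$. The latter is a compact solid torus.

The conformal sub-Laplacian is $P=-\Delta_{\Sp}+\p_{\theta_1}^2+1$, that is,
\begin{equation}\label{eq:P}
\varrho P=-\p_x^2-(s\p_{\theta_1}-\p_{\theta_2})^2+\varrho .
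\end{equation}
We use two classical facts, see \cite{G80} and \cite[Section 1]{BFM13}. First, $G=P^{-1}$ has the kernel
\[
G(X,Y)=c_0\,|1-X\cdot\overline Y|^{-1},\qquad c_0>0 .
\]
Secondly, the Cayley transform
\[
\mathcal C(z,t)=\Big(\frac{2z}{1+|z|^2-it},\ \frac{1-|z|^2+it}{1+|z|^2-it}\Big)
\]
is a diffeomorphism of $\He$ onto $\Sp\setminus\{(0,-1)\}$, and with $J=|1+|z|^2-it|^{-1}$ one has
\begin{equation}\label{eq:Cayley}
-\cL(J\,u\circ\mathcal C)=4J^3\,(Pu)\circ\mathcal C .
\end{equation}
The omitted point lies on the circle $x=+\infty$. By H\"ormander's theorem \cite{H67}, solutions of all the equations below are smooth. We call solutions of $Pu=0$ \emph{free}.

A \emph{potential} on $\Sp$ will always be a real, smooth function $q$ with $|q|\le\frac12$. Since $1+q>0$, solutions of $(P+q)u=0$ near $D_r$ satisfy the maximum principle $\sup_{D_r}|u|=\sup_{\Sigma_r}|u|$. As $G$ has a positive kernel and $G1=1$, the operator
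\[
R_q=(1+Gq)^{-1}
\]
has norm at most $2$ on the continuous functions on any compact set containing $\supp q$. If $f$ is free in a neighbourhood of $\supp q$, then $u=R_qf=f-G(qu)$ solves $(P+q)u=0$ in that neighbourhood. We set $G_q=R_qG=(P+q)^{-1}$ and note that
\begin{equation}\label{eq:res}
R_{q+v}=R_q-G_qvR_{q+v}=R_q-G_qvR_q+O(\|v\|_\infty^2).
\end{equation}

\subsection{Kernel estimates and propagation of smallness}

\begin{lem}\label{lem:kernel}
Let $Y=(x,\theta)$ and $|X-Y|\ge\ell>0$. Then $G(X,Y)\le C\ell^{-2}$ and $|\nabla G(X,Y)|\le C\ell^{-4}$. As a function of $\theta$, the kernel extends holomorphically to a complex ball of radius $c\ell^2$, where it is bounded by $C\ell^{-2}$. Moreover, $G$ maps $L^\infty(\Sp)$ boundedly to $C^{0,1/5}(\Sp)$.
\end{lem}

\begin{proof}
The functions $1-X\cdot\overline Y$ and $1-\overline X\cdot Y$ are trigonometric polynomials in $\theta$ of bounded degree with bounded coefficients. For real $\theta$ their modulus is at least $\frac12|X-Y|^2$. This gives the first claims. Since $X\cdot\overline Y$ is uniformly distributed in the unit disc, $G(X,\cdot)\in L^{3/2}$, so that its integral over a ball of radius $\ell$ is $O(\ell)$. Hence $\|G(X,\cdot)-G(X',\cdot)\|_{L^1}\le C(\ell+\ell^{-4}|X-X'|)$ for $\ell\ge2|X-X'|$, and we take $\ell\asymp|X-X'|^{1/5}$.
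\end{proof}

We will use the two constants theorem \cite[Section 4.3]{R95} in the following form. There is an absolute $\vartheta\in(0,1)$ such that every holomorphic $f$ with $|f|\le A$ in $\{|\tau|<4\rho\}$ satisfies
\begin{equation}\label{eq:two}
\sup_{|\tau|\le2\rho}|f|\le A^{1-\vartheta}\Big(\sup_{[\rho,2\rho]}|f|\Big)^{\vartheta}.
\end{equation}

\subsection{Separation of variables}
For $n\in\C^2$ we set
\[
\alpha_n(x)=n_1s(x)-n_2 .
\]
In a shell in which a potential $w$ depends only on $x$, the $n$-th Fourier coefficient in $\theta$ of a solution of $(P+w)u=0$ satisfies
\begin{equation}\label{eq:ode}
\psi''=\big(\alpha_n^2+\varrho(1+w)\big)\psi .
\end{equation}

\begin{lem}\label{lem:decay}
Let $n\in\Z^2$, $x\in[0,1]$, $\delta\in(0,1]$, and let $\psi$ solve \eqref{eq:ode} on $I=[x-\delta,x+\delta]$. Then $|\psi(x)|\le2e^{-c\delta^2|n|}\sup_I|\psi|$.
\end{lem}

\begin{proof}
We may assume that $\psi$ is real. If $|n_1|\le|n_2|/2$, then $|\alpha_n|\ge|n|/2$. Otherwise $|\alpha_n'|\ge c|n|$ on $I$. In both cases $|\alpha_n|\ge c\delta|n|$ on $I$ outside an interval of length $\delta/2$. Each half of $I$ therefore contains an interval of length $\delta/4$ on which this bound holds. At its midpoint, comparison with a hyperbolic cosine gives $|\psi|\le2e^{-c\delta^2|n|}\sup_I|\psi|$. Since $|\psi|$ is convex, the same bound holds at $x$.
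\end{proof}

Let $w=0$ and $n\in\Z^2$. The Frobenius method in the variable $s$ gives a solution $\phi_n=s^{|n_2|/2}(1+O(s))$ of \eqref{eq:ode}, where the second factor is analytic in $|s|<1$. Every solution which is bounded at $-\infty$ is a multiple of it. Thus
\[
e_n=\phi_n(x)e^{in\cdot\theta}
\]
is smooth and free in $\{-\infty\le x<\infty\}$, and $e_{-n}=\overline{e_n}$. By \eqref{eq:ode} and the associated Riccati equation, $\phi_n>0$ and $0\le\phi_n'/\phi_n\le2|n|+1$. Lemma \ref{lem:decay} yields
\begin{equation}\label{eq:phi}
\phi_n(r)\le2e^{-c\delta^2|n|}\phi_n(r+\delta),\qquad r\in[0,1],\ \delta\in(0,1].
\end{equation}

\subsection{The data on the sphere}
Let $q$ be a potential supported in $D_r$, $r\in[0,1]$. For $f,g$ free near $D_r$ we define
\[
T_q(f,g)=\int_{\Sp}q\,(R_qf)\,g\,dX .
\]
For a bilinear form $T$ on such functions we set
\[
\|T\|_r=\sup_{n,n'\in\Z^2}\frac{|T(e_n,e_{n'})|}{\phi_n(r)\phi_{n'}(r)} .
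\]
Part (i) of the next lemma is a form of Alessandrini's identity \cite{A88}.

\begin{lem}\label{lem:T}
Let $q,\tilde q$ be potentials supported in $D_r$.
\begin{itemize}
\item[(i)] The form $T_q$ is symmetric, and $(T_q-T_{\tilde q})(f,g)=\int(q-\tilde q)\,(R_qf)\,(R_{\tilde q}g)\,dX$.
\item[(ii)] If $\delta\in(0,1]$ and $f,g$ are free near $D_{r+\delta}$, then
\[
|(T_q-T_{\tilde q})(f,g)|\le C\delta^{-8}\|T_q-T_{\tilde q}\|_r\,\sup_{D_{r+\delta}}|f|\,\sup_{D_{r+\delta}}|g| .
\]
\item[(iii)] Let $r=\frac12$ and $\|T_q-T_{\tilde q}\|_r=0$. If $(P+q)u=0$ in an open set $\mathcal O\supset D_1$, then there is a solution $\tilde u$ of $(P+\tilde q)\tilde u=0$ in $\mathcal O$ with $\tilde u=u$ outside $D_1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $u=R_qf$ and $v=R_{\tilde q}g$. Inserting $f=u+G(qu)$ and $g=v+G(\tilde qv)$ and using the symmetry of $G$, we find $T_q(f,g)-T_{\tilde q}(g,f)=\int(q-\tilde q)uv\,dX$. The case $q=\tilde q$ gives the symmetry, and the identity follows.

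(ii) The Fourier series of $f$ has the form $\sum f_ne_n$ with $|f_n|\phi_n(r+\delta)\le\sup|f|$. By \eqref{eq:phi} it converges uniformly on $D_r$, and $\sum|f_n|\phi_n(r)\le C\delta^{-4}\sup|f|$. We expand $g$ in the same way.

(iii) Let $\chi\in C_c^\infty(\mathcal O)$ be equal to one near $D_1$, and put $f=(P+q)(\chi u)$. Then $f\in C_c^\infty(\Sp\setminus D_1)$ and $\chi u=G_qf$. For every $f'\in C_c^\infty(\Sp\setminus D_1)$ we have
\[
\int(G_qf)f'\,dX=\int(Gf)f'\,dX-T_q(Gf,Gf').
\]
By (ii), it follows that $G_{\tilde q}f=G_qf$ outside $D_1$. The function $\tilde u=(1-\chi)u+G_{\tilde q}f$ has the required properties.
\end{proof}

\section{Poles of the Green's Function and the Construction of a Filter}\label{sec:poles}

In this section and the next, $r\in[0,\frac12]$ and $K$ is an integer larger than a suitable absolute constant. All estimates are uniform in $r$, and $o(1)$ refers to $K\to\infty$. We set
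\begin{gather*}
\sigma=\log K,\qquad\delta=\sigma^{-2},\qquad M=K^{9/5},\qquad d=K^{-3/4},\qquad N=\lfloor K^{1/4}\rfloor,\\
\cB=\{n\in\Z^2:|n|\le K\}.
\end{gather*}
Note that $\sigma\sqrt M=o(K)$ and $K=o(Md)$. We choose a prime $Q\in[K^{1/25},2K^{1/25}]$ and a point $x_0\in[r+\frac32\delta,r+2\delta]$ with $\mu:=s(x_0)\in Q^{-1}\Z$. Further, let
\[
\mathcal A=\{x_0+d,\ x_0+2d,\dots,x_0+Nd\},\qquad x_1=x_0+(N+1)d,\qquad r'=x_1+d .
\]
Then $r'-x_0\le2K^{-1/2}$. Let $\varphi_\ell$ be a standard non-negative mollifier on $\R$, supported in $[-\ell,\ell]$. At each point of $\mathcal A$ we place a weak wall, by defining $w=w(x)$ through
\begin{equation}\label{eq:w}
\varrho w=-e^{-\sigma^2}\sum_{a\in\mathcal A}\varphi_{K^{-2}}(x-a).
\end{equation}
We study \eqref{eq:ode} for this $w$ and for complex frequencies in the sets
\[
\cU_a=\{n\in\C^2:\ |n_1-M|<M/100,\ |n_2-s(a)n_1|<20K\},\qquad a\in\mathcal A .
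\]

\subsection{The Green's function at complex frequencies}

\begin{lem}\label{lem:Ric}
Let $\psi''=(\alpha^2+V)\psi$ along a segment in $\C$ which is traversed in the unit direction $e$. Assume that $|\alpha'|+|V|\le M$ and $\re(e\alpha)\le-2\sqrt M$ on the segment. If
\begin{equation}\label{eq:Ric}
\psi\ne0\quad\text{and}\quad|\psi'/\psi+\alpha|\le\sqrt M
\end{equation}
at the initial point, then \eqref{eq:Ric} holds on the whole segment.
\end{lem}

\begin{proof}
The function $v=\psi'/\psi+\alpha$ satisfies $v'=\alpha'+V+2\alpha v-v^2$. At a point where $|v|=\sqrt M$, the derivative of $|v|$ along the segment is at most $M-4M+M<0$. Hence $|v|$ cannot exceed $\sqrt M$, and in particular $\psi$ cannot reach zero.
\end{proof}

Let $n\in\cU_a$. Then $\alpha_n(x)=n_1(s(x)-s(a))+O(K)$, so that $\pm\re\alpha_n(x)\ge cMd$ for real $x$ with $\pm(x-a)\ge d/2$. The coefficient in \eqref{eq:ode} converges exponentially as $x\to\pm\infty$. The usual Volterra equations thus give solutions $\psi_\pm\sim e^{-\alpha_n(\pm\infty)x}$ which decay at $\pm\infty$, are holomorphic in $n$, and satisfy $\psi_\pm'/\psi_\pm+\alpha_n\to0$ there. By Lemma \ref{lem:Ric},
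\begin{equation}\label{eq:Jost}
\psi_\pm\text{ satisfies \eqref{eq:Ric} with }\alpha=\alpha_n\text{ for }\pm(x-a)\ge d/2 .
\end{equation}
We write $[f,g]=f'g-fg'$ and define the holomorphic function
\[
\cF(n)=\frac{[\psi_-,\psi_+]}{\psi_-(x_0)\psi_+(x_1)},\qquad n\in\cU_a .
\]
On $[x_0,x_1]$ we have $|\alpha_n|\le CMK^{-1/2}$. Evaluating the Wronskian at $x_1$, and using \eqref{eq:Jost} and Gronwall's inequality, we obtain
\begin{equation}\label{eq:Fbound}
|\cF|\le\exp(CK^{4/5})\quad\text{on }\cU_a .
\end{equation}

For real $n\in\cU_a$ both $\psi_\pm$ are positive, $\psi_-$ increases and $\psi_+$ decreases. The Green's function of \eqref{eq:ode} on $\R$ is $g_n(x,y)=\psi_-(x)\psi_+(y)/[\psi_-,\psi_+]$ for $x\le y$. It is also the Green's function for the frequency $-n$. For $y\ge x_0$ we have $g_n(x_0,y)\le\psi_-(x_0)/\psi_-'(x_0)$. Hence, by \eqref{eq:Jost},
\begin{equation}\label{eq:gbound}
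0<g_n(x_0,y)\le1,\qquad|\p_yg_n(x_0,y)|\le CM\qquad\text{for }|y-x_1|\le d/2 .
\end{equation}
We abbreviate $g_n=g_{-n}=g_n(x_0,x_1)=1/\cF(n)$.

\begin{lem}[Poles]\label{lem:pole}
For each $a\in\mathcal A$ there is a holomorphic function $Z_a$ on $\{|\lambda-M|<M/100\}$ such that
\[
\cF\big(\lambda,\ s(a)\lambda+Z_a(\lambda)\big)=0,\qquad Z_a(\lambda)=i\sigma\sqrt{s'(a)\lambda}+O(\sqrt M).
\]
\end{lem}

\begin{proof}
We argue in four steps.

\emph{Step 1: Parametrization by the turning point.}
For $|\lambda-M|<M/100$ and $|\zeta-i\sigma|<\sigma/10$ we set
\[
\omega=s'(a)\lambda,\qquad z=a+\zeta/\sqrt\omega,\qquad n=(\lambda,\lambda s(z)).
\]
Then $|\omega|\asymp M$, $|z-a|=o(d)$ and $n\in\cU_a$. In the complex disc $|x-a|<d$ we have
\begin{equation}\label{eq:alpha}
\alpha_n(x)=\lambda(s(x)-s(z))=\omega(x-z)(1+O(d)).
\end{equation}
Let $\chi_\pm$ be the holomorphic solutions of $\chi''=(\alpha_n^2+\varrho)\chi$ in this disc which agree with $\psi_\pm$ for $K^{-2}\le\pm(x-a)\le d/2$.

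\emph{Step 2: The solutions near the turning point.}
On the segment from $a\pm d/2$ to $z$ the direction is $e=\mp1+o(1)$, and \eqref{eq:alpha} gives $\re(e\alpha_n)\le-cM|x-z|$. By \eqref{eq:Jost} and Lemma \ref{lem:Ric}, $\chi_\pm$ satisfies \eqref{eq:Ric} on this segment as long as $|x-z|\ge C/\sqrt M$.

Let $\Psi_\pm(y)$ be $\chi_\pm(z+y/\sqrt\omega)$, multiplied by a constant so that $|\Psi_\pm(0)|+|\Psi_\pm'(0)|=1$. On discs whose radii tend to infinity, these functions solve
\[
\Psi''=\big(y^2(1+O(d))+O(M^{-1})\big)\Psi .
\]
Consider any sequence of parameters with $K\to\infty$. Along a subsequence, $\Psi_\pm$ converges locally uniformly to a non-zero solution of $\Psi''=y^2\Psi$. The limit satisfies $|\Psi'+y\Psi|\le C|\Psi|$ on an unbounded part of a ray with $|\arg(\pm y)|\le1/100$, and so it decays along that ray. It is therefore a multiple of $\mathsf D(\pm y)$, where $\mathsf D(y)=U(0,\sqrt2\,y)$ is the parabolic cylinder function.

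We recall from \cite[\S12.2, \S12.9]{DLMF} that $\mathsf D(y)$ and $\mathsf D(-y)$ are linearly independent, and that $\mathsf D(y)\sim cy^{-1/2}e^{-y^2/2}$ in closed subsectors of $|\arg y|<3\pi/4$. For large $A>0$, both $\mathsf D(\pm y)$ are thus non-zero at $y=-iA$ and have logarithmic derivative $-y+O(1/A)$ there. We fix a large absolute constant $A$ and put $z_*=z-iA/\sqrt\omega$. Since the sequence was arbitrary, the following holds for large $K$, uniformly in all parameters. Both $\chi_\pm$ satisfy \eqref{eq:Ric} at $z_*$, and
\begin{equation}\label{eq:Wr1}
\frac{[\chi_-,\chi_+]}{\chi_-(z_*)\chi_+(z_*)}=\sqrt\omega\,(c_A+o(1))
\end{equation}
with a constant $c_A\ne0$.

\emph{Step 3: From the turning point to the wall.}
On the segment from $z_*$ to $a$, the variable $y=\sqrt\omega(x-z)$ runs from $-iA$ to $-\zeta$. Both $y$ and its direction of motion make an angle of at most $1/9$ with $-i$, and $|y|\ge A$. By \eqref{eq:alpha}, $\re(e\alpha_n)\le-A|\omega|^{1/2}/2\le-2\sqrt M$ if $A$ was chosen large enough. Hence both $\chi_\pm$ satisfy \eqref{eq:Ric} on this segment, whose length is $O(\sigma/\sqrt M)$. It follows that
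\[
\int_{z_*}^a\Big(\frac{\chi_-'}{\chi_-}+\frac{\chi_+'}{\chi_+}\Big)dx=-2\int_{z_*}^a\alpha_n\,dx+O(\sigma)=-\zeta^2+O(\sigma).
\]
As $\log\sqrt\omega=O(\sigma)$, we infer from \eqref{eq:Wr1} that
\begin{equation}\label{eq:Wr2}
\frac{[\chi_-,\chi_+]}{\chi_-(a)\chi_+(a)}=\exp\big(\zeta^2+O(\sigma)\big).
\end{equation}
The term $O(\sigma)$ is holomorphic in $(\lambda,\zeta)$, because the integral above and a logarithm of \eqref{eq:Wr1} are.

\emph{Step 4: Crossing the wall.}
At $a$ we have $|\chi_\pm'/\chi_\pm|\le K$, and $|\alpha_n|\le K$ for $|x-a|\le K^{-2}$. On this interval Gronwall's inequality therefore gives $\chi_\pm=\chi_\pm(a)(1+o(1))$ and then $\psi_-=\chi_-(a)(1+o(1))$. The function $[\psi_-,\chi_+]$ equals $[\chi_-,\chi_+]$ to the left of the wall and $[\psi_-,\psi_+]$ to the right of it. Its derivative is $\varrho w\psi_-\chi_+$. By \eqref{eq:w} and \eqref{eq:Wr2},
\[
\frac{[\psi_-,\psi_+]}{\chi_-(a)\chi_+(a)}=\exp\big(\zeta^2+O(\sigma)\big)-\exp\big(-\sigma^2+o(1)\big),
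\]
with holomorphic error terms. Equating the two exponents gives a holomorphic equation of the form $\zeta^2+\sigma^2+O(\sigma)=0$. By Rouch\'e's theorem it has exactly one solution in $|\zeta-i\sigma|<\sigma/20$, counted with multiplicity. This solution is holomorphic in $\lambda$ and equals $i\sigma+O(1)$. For it we have $\cF(n)=0$, and we set
\[
Z_a(\lambda)=\lambda(s(z)-s(a))=\zeta\sqrt\omega+O(\sigma^2).\qedhere
\]
\end{proof}

By Cauchy's estimates, for $|\lambda-M|\le M/200$ we have
\begin{equation}\label{eq:Z}
\im Z_a\asymp|Z_a|\asymp\sigma\sqrt M,\qquad\im Z_a'\asymp|Z_a'|\asymp\sigma/\sqrt M .
\end{equation}

\subsection{The filter}
For $a\in\mathcal A$ let $\xi_a=-2K+4K(a-x_0)/(Nd)$. These points form a grid in $[-2K,2K]$ with spacing $4K/N\asymp K^{3/4}$. Let $\cD\subset\Z^2$ be the set of frequencies
\[
\Delta=\big(\lambda,\ \lfloor s(a)\lambda+\re Z_a(\lambda)-\xi_a\rfloor\big),\qquad a\in\mathcal A,\quad\lambda\in10K\Z\cap[M,M+M/400].
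\]
For equal $\lambda$ and different $a$, the second components differ by at least $cMd-CK\ge10K$. Hence different pairs $(a,\lambda)$ give different points, and
\begin{equation}\label{eq:sep}
\text{distinct points of }\cD\cup(-\cD)\cup\{0\}\text{ have distance at least }10K .
\end{equation}
All these points satisfy $|\Delta|\le\frac32M$. If $\Delta$ belongs to $a$, then $n+\Delta\in\cU_a$ for all $n\in\C^2$ with $|n|\le4K$.

\begin{prop}[Filter]\label{prop:filter}
For every family $(\beta_n)_{n\in\cB}$ of complex numbers there are $\Delta\in\cD$ and a holomorphic function $F$ on $\{n\in\C^2:|n|<4K\}$ with $|F|\le\exp(K^{0.97})$ such that
\[
\Big|\sum_{n\in\cB}F(n)\,g_{n+\Delta}\,\beta_n\Big|\ge\max_{n\in\cB}|\beta_n| .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Location of the poles.}
Let $\eta(n)=n_2-\mu n_1$. For $\Delta\in\cD$ associated with $(a,\lambda)$ and for complex $|t|\le4K$ we set
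\[
\zeta_\Delta(t)=s(a)\lambda-\Delta_2+Z_a(\lambda+t)+(s(a)-\mu)t .
\]
By Lemma \ref{lem:pole}, the function $\cF(l)/(l_2-s(a)l_1-Z_a(l_1))$ is holomorphic on $\cU_a$. By the maximum principle in $l_2$, it obeys the bound \eqref{eq:Fbound}. Denote its value at $l=n+\Delta$ by $H_\Delta(n)$. The denominator is then $\eta(n)-\zeta_\Delta(n_1)$, and so
\begin{equation}\label{eq:simple}
\frac1{\eta(n)-\zeta_\Delta(n_1)}=H_\Delta(n)\,g_{n+\Delta},\qquad n\in\cB .
\end{equation}
Since $|s(a)-\mu|\le K^{-1/2}$, the estimates \eqref{eq:Z} give, for $|t|\le4K$,
\begin{equation}\label{eq:zeta}
\re\zeta_\Delta(t)=\xi_a+O(K^{1/2}),\qquad\im\zeta_\Delta(t)\asymp\sigma\sqrt M .
\end{equation}
Moreover,
\begin{equation}\label{eq:zetasep}
|\zeta_\Delta(t)-\zeta_{\Delta'}(t)|\ge1\qquad\text{for }\Delta\ne\Delta' .
\end{equation}
Indeed, if $a\ne a'$, the real parts differ by at least $cK^{3/4}$. If $a=a'$ and $\lambda>\lambda'$, the imaginary parts differ by $\int_{\lambda'}^{\lambda}\im Z_a'(\tau+t)\,d\tau\ge cK\sigma/\sqrt M\ge1$.

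\emph{Step 2: A function with one dominant value.}
Let $|\beta_n|$ be maximal at $n^0\in\cB$, and put $\eta_0=\eta(n^0)\in[-2K,2K]$. Let $\cD_0$ consist of those $\Delta\in\cD$ for which $|\xi_a-\eta_0|\le\sqrt M$. Then
\[
\#\cD_0\asymp\frac{\sqrt M}{K^{3/4}}\cdot\frac MK=K^{19/20}.
\]
With $\sinc\tau=\sin(\pi\tau)/(\pi\tau)$ we define
\[
B_t(\eta)=\prod_{\Delta\in\cD_0}\frac{\eta-\overline{\zeta_\Delta(\bar t)}}{\eta-\zeta_\Delta(t)},\qquad
\Theta(n)=\sinc^2\Big(\frac{n_1-n_1^0}Q\Big)\,\frac{B_{n_1}(\eta(n))-B_{n_1}(\eta_0)}{\eta(n)-\eta_0},
\]
where the quotient is the derivative if $\eta(n)=\eta_0$. For real $t$ we have $|B_t|=1$ on $\R$. By \eqref{eq:zeta}, with $\zeta_\Delta$ evaluated at $n_1^0$,
\[
|\Theta(n^0)|=\sum_{\Delta\in\cD_0}\frac{2\im\zeta_\Delta}{|\eta_0-\zeta_\Delta|^2}\ge\frac{c\,\#\cD_0}{\sigma\sqrt M}\ge\frac{cK^{1/20}}\sigma .
\]
On $\Z^2$ the function $\eta$ takes values in $Q^{-1}\Z$. As $Q$ is prime and $0<\mu<1$, each of its level sets is parametrized by $n_1$ in one residue class modulo $Q$. On the level set $\eta=\eta_0$ the factor $\sinc^2$ vanishes except at $n^0$. On every other level set it sums to one, since $\sum_{j\in\Z}\sinc^2(\tau+j)=1$. Hence
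\[
\sum_{n\in\cB\setminus\{n^0\}}|\Theta(n)|\le\sum_{0<|j|\le4KQ}\frac{2Q}{|j|}\le CK^{1/25}\sigma .
\]
Consequently $|\sum_{\cB}\Theta(n)\beta_n|\ge\max|\beta_n|$.

\emph{Step 3: Partial fractions.}
By \eqref{eq:zetasep}, the poles of $B_t$ are simple. By \eqref{eq:zeta} and \eqref{eq:zetasep}, the residues $b_\Delta(t)$ are holomorphic in $|t|<4K$ and bounded by $K^{\#\cD_0}$. We have
\[
\frac{B_t(\eta)-B_t(\eta_0)}{\eta-\eta_0}=\sum_{\Delta\in\cD_0}\frac{b_\Delta(t)}{\zeta_\Delta(t)-\eta_0}\cdot\frac1{\eta-\zeta_\Delta(t)} .
\]
By \eqref{eq:simple}, it follows that $\Theta(n)=\sum_{\cD_0}F_\Delta(n)g_{n+\Delta}$ on $\cB$, where
\[
F_\Delta(n)=\sinc^2\Big(\frac{n_1-n_1^0}Q\Big)\frac{b_\Delta(n_1)}{\zeta_\Delta(n_1)-\eta_0}H_\Delta(n).
\]
For $|n|<4K$ we have $\log|F_\Delta|\le C(K^{24/25}+\sigma K^{19/20}+K^{4/5})$. By Step 2, one of the functions $F=(\#\cD_0)F_\Delta$ has the required properties.
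\end{proof}

\section{Quantitative Independence of Products of Solutions}\label{sec:prod}

We keep the notation of Section \ref{sec:poles}. Let $\mathcal S=\{r+\delta<x<r'\}$, and recall that $r'\le r+3\delta$. We normalize the incoming modes by $\tilde e_n=e_n/\phi_n(r')$, so that $|\tilde e_n|\le1$ on $D_{r'}$.

\begin{prop}\label{prop:key}
Let $q$ be a potential supported in $D_r$ with $|q|\le\frac14$. There is a real $b\in C_c^\infty(\mathcal S)$, with $\|b\|_{C^m}\le C_m/K$ for all $m$, such that the solutions $u_n=R_{q+b}\tilde e_n$ have the following property. For every matrix $(E_{nn'})_{n,n'\in\cB}$ with $E_{nn'}=E_{n'n}=\overline{E_{-n,-n'}}$ there is a real $\kappa\in C_c^\infty(\mathcal S)$ with
\[
\int\kappa\,u_nu_{n'}\,dX=E_{nn'}\quad(n,n'\in\cB),\qquad
\|\kappa\|_{C^m}\le C_m\,e^{(m+1)K^{0.997}}\max|E_{nn'}|\quad(m\ge0).
\]
\end{prop}

The potential $b$ has three parts: the walls \eqref{eq:w}, a layer at $x_1$ which shifts frequencies by $\pm\cD$, and a grid of small bumps at $x_0$. We use the scales
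\begin{gather*}
\ell_1=e^{-K^{0.985}},\qquad\epsilon_1=e^{-K^{0.99}},\qquad\ell_2=e^{-K^{0.992}},\qquad\epsilon_2=e^{-K^{0.994}},\\
\ell_3=e^{-K^{0.996}},\qquad\epsilon_*=e^{-K/\sigma^5}.
\end{gather*}
For large $K$, each of them is smaller than any fixed power of the preceding one.

We write $X_\theta=(x_0,\theta)$, and let $\Gamma$ be the grid $2\pi K^{-2}\Z^2$ in $(\R/2\pi\Z)^2$. For $Y\in\Sigma_{x_0}$ let $\varphi_{Y,\ell}\ge0$ be a smooth function on $\Sp$ with integral one, supported within distance $\ell$ of $Y$, with $\|\varphi_{Y,\ell}\|_{C^m}\le C_m\ell^{-m-3}$. For fixed $\ell$ we take these functions to be translates of each other in $\theta$. We define the real functions
\[
w_1=\varrho^{-1}\varphi_{\ell_1}(x-x_1)\sum_{\Delta\in\cD\cup(-\cD)}e^{i\Delta\cdot\theta},\qquad
w_2=\sum_{\theta\in\Gamma}\varphi_{X_\theta,\ell_2},\qquad
b=w+\epsilon_1w_1+\epsilon_2w_2 .
\]
Then $b\in C_c^\infty(\mathcal S)$ and
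\[
\|b\|_{C^m}\le C_m\big(e^{-\sigma^2}K^{2m+2}+\epsilon_1\ell_1^{-m-2}+\epsilon_2\ell_2^{-m-3}\big)\le C_m/K .
\]

We add the three parts one at a time. Let $W_0=q+w$, $W_1=W_0+\epsilon_1w_1$ and $W_2=W_1+\epsilon_2w_2$. Put $u_{k,n}=R_{W_k}\tilde e_n$, so that $|u_{k,n}|\le2$ on $D_{r'}$. In the next three lemmas, $(c_{nn'})_{n,n'\in\cB}$ is an arbitrary complex symmetric matrix with $\max|c_{nn'}|=1$, and
\[
\Phi_k(X,Y)=\sum_{n,n'\in\cB}c_{nn'}\,u_{k,n}(X)\,u_{k,n'}(Y).
\]
We prove a lower bound for $\Phi_0$ at some pair of points, then for $\Phi_1$ near the diagonal, and finally for $\Phi_2$ on the diagonal.

\subsection{A lower bound on a pair of tori}
For $n\in\cB$ let $\hat u_{n,j}(x)$ be the $j$-th Fourier coefficient of $u_{0,n}$. It solves \eqref{eq:ode} with frequency $j$ for $x>r$. If $j\notin\cB$, it is also a Fourier coefficient of $-G(W_0u_{0,n})$, and so it is bounded by one on $\R$. By Lemma \ref{lem:decay},
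\begin{equation}\label{eq:trunc}
u_{0,n}=\sum_{j\in\cB}\hat u_{n,j}(x)e^{ij\cdot\theta}+O(\epsilon_*)\qquad\text{for }x_0\le x\le r' .
\end{equation}

\begin{lem}\label{lem:0}
The numbers $\beta_{jj'}=\sum_{n,n'}c_{nn'}\hat u_{n,j}(x_1)\hat u_{n',j'}(x_0)$ satisfy
\[
\max_{j,j'\in\cB}|\beta_{jj'}|\ge\exp(-CK^{1/2}).
\]
\end{lem}

\begin{proof}
Consider any combination $u=\sum_{n\in\cB}c_nu_{0,n}$, and let $A=\sup_{D_{x_0}}|u|$. For $j\in\cB$, the equation \eqref{eq:ode} on $[x_0-1/K,x_0]$ gives $|\hat u_j'(x_0)|\le CKA$. By Gronwall's inequality, $|\hat u_j|\le Ae^{CK^{1/2}}$ on $[x_0,r']$. The $c_n$ are the Fourier coefficients of $u+G(W_0u)$ on $\Sigma_{r'}$. Using \eqref{eq:trunc}, we obtain
\[
\max|c_n|\le2\sup_{D_{r'}}|u|\le Ae^{CK^{1/2}}+K^C\epsilon_*\max|c_n| .
\]
We absorb the last term. By the maximum principle, $\max|c_n|\le e^{CK^{1/2}}\sup_{\Sigma_x}|u|$ for $x=x_0$ and for $x=x_1$. Applying this in each variable of $\Phi_0$ shows that $\sup_{\Sigma_{x_1}\times\Sigma_{x_0}}|\Phi_0|\ge e^{-CK^{1/2}}$. The claim follows from \eqref{eq:trunc}.
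\end{proof}

\subsection{A lower bound near the diagonal}
From now on $\rho=K^{-5}$.

\begin{lem}\label{lem:1}
There are $\theta^0\in\Gamma$ and $v\in[1,2]^2$ with $|\Phi_1(X_{\theta^0},X_{\theta^0+\rho v})|\ge\epsilon_1^2$.
\end{lem}

\begin{proof}
\emph{Step 1: The effect of the layer.}
Let $f_n$ be the product of $w_1$ and the finite sum in \eqref{eq:trunc}. By \eqref{eq:res} and \eqref{eq:trunc}, $u_{1,n}=u_{0,n}-\epsilon_1G_{W_0}f_n+O(\epsilon_1\ell_1)$. The function $G_wf_n$ is bounded by $K^C/\ell_1$. It contains only the frequencies $j+\Delta$ with $j\in\cB$ and $\Delta\in\pm\cD$, and the corresponding coefficients are
\[
\int g_{j+\Delta}(x,y)\,\varphi_{\ell_1}(y-x_1)\,\hat u_{n,j}(y)\,dy .
\]
Lemma \ref{lem:decay} at $x=r$ and the maximum principle show that $G_wf_n=O(\epsilon_*)$ on $D_r$. Hence
\[
G_{W_0}f_n=G_wf_n-G_{W_0}(q\,G_wf_n)=G_wf_n+O(\epsilon_*).
\]
By \eqref{eq:ode}, $|\hat u_{n,j}'|\le CK$ near $x_1$ for $j\in\cB$. Together with \eqref{eq:gbound}, this gives
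\begin{equation}\label{eq:u1}
u_{1,n}(X_\theta)=\sum_{j\in\cB}\hat u_{n,j}(x_0)e^{ij\cdot\theta}-\epsilon_1\sum_{\Delta\in\pm\cD}\sum_{j\in\cB}g_{j+\Delta}\hat u_{n,j}(x_1)e^{i(j+\Delta)\cdot\theta}+O(K^C\epsilon_1\ell_1).
\end{equation}

\emph{Step 2: Selection of one frequency.}
Let $\nu=j+j'$ for a pair at which $|\beta_{jj'}|$ is maximal. For $j\in\cB$ set $\beta_j=\beta_{j,\nu-j}$ if $\nu-j\in\cB$, and $\beta_j=0$ otherwise. Let $\Delta$ and $F$ be given by Proposition \ref{prop:filter} for this family.

We insert \eqref{eq:u1} into $\Phi_1(X_\theta,X_{\theta+\omega})$ with $\omega\in\R^2$. All frequencies in $\theta$ which occur in the main terms are smaller than $K^2/2$, so that the corresponding exponentials are orthogonal on $\Gamma$. By \eqref{eq:sep} and the symmetry of $(c_{nn'})$,
\begin{equation}\label{eq:DFT}
\frac1{\#\Gamma}\sum_{\theta\in\Gamma}e^{-i(\Delta+\nu)\cdot\theta}\,\Phi_1(X_\theta,X_{\theta+\omega})=-\epsilon_1S(\omega)+O(K^C\epsilon_1\ell_1),
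\end{equation}
where
\[
S(\omega)=\sum_{j\in\cB}g_{j+\Delta}\,\beta_j\,\big(e^{i(\nu-j)\cdot\omega}+e^{i(j+\Delta)\cdot\omega}\big).
\]

\emph{Step 3: A lower bound for $S$.}
Let $L=\lceil K^{0.98}\rceil$, and let $F_L$ be the Taylor polynomial of $F$ at zero of degree $L$. By Cauchy's estimates, $|F-F_L|\le2^{-L}$ on $\cB$, and $|F_L(l)|\le K^L$ for $|l|\le2M$. The polynomial
\[
\chi(t)=\sum_{k=2L}^{4L-1}\binom{4L-1}kt^k(1-t)^{4L-1-k}
\]
satisfies $1-\chi(t)=\chi(1-t)$, and $|\chi(t)|\le(8|t|)^{2L}$ for $|t|\le1$. We put $\Pi(l)=F_L(l-\Delta)\,\chi(l_1/\Delta_1)$. Since $K/\Delta_1\le K^{-4/5}$, we have for $j\in\cB$
\[
|\Pi(\nu-j)|\le K^L(24K^{-4/5})^{2L}\le2^{-L},\qquad\Pi(j+\Delta)=F(j)+O(2^{-L}).
\]
Proposition \ref{prop:filter}, \eqref{eq:gbound} and Lemma \ref{lem:0} now imply that
\[
|\Pi(-i\nabla)S(0)|\ge(1-CK^22^{-L})\max|\beta_j|\ge\exp(-CK^{1/2}).
\]
The degree of $\Pi$ is at most $5L$, and its coefficients are bounded by $K^{CL}$. By Cauchy's estimates, the supremum of $|S|$ on the complex polydisc $|\omega|\le2\rho$ is thus at least $K^{-CL}$. On the other hand, $|S|\le K^C$ for $|\omega|<4\rho$. Applying \eqref{eq:two} in each of the two variables, we find $\omega\in[\rho,2\rho]^2$ with $|S(\omega)|\ge K^{-CL}$, for a larger $C$.

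Since $L\sigma=o(K^{0.985})$, the first term on the right of \eqref{eq:DFT} dominates the error, and the right hand side has modulus at least $\epsilon_1^2$. The claim follows with $v=\omega/\rho$.
\end{proof}

\subsection{A lower bound on the diagonal}
The last step uses the singularity of $G$. Along a line transversal to the contact planes it behaves like $1/|\tau|$, and the analytic continuations from the two sides have opposite signs.

\begin{lem}\label{lem:2}
We have $\sup_{Y\in\Sigma_{x_0}}|\Phi_2(Y,Y)|\ge\epsilon_2\ell_2$.
\end{lem}

\begin{proof}
\emph{Step 1: The effect of the bumps.}
We call a function on $\Sigma_{x_0}$ \emph{regular} if it extends holomorphically to $|\im\theta|\le K^{-2}$ and is bounded by $K^C$ there. The potential $W_1$ vanishes for $|x-x_0|\le d/2$. By Lemma \ref{lem:kernel}, $u_{1,n}=\tilde e_n-G(W_1u_{1,n})$ is regular, and $|\nabla u_{1,n}|\le K^C$ for $|x-x_0|\le d/4$. The function
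\[
(G_{W_1}-G)(w_2u_{1,n})=-G\big(W_1R_{W_1}G(w_2u_{1,n})\big)
\]
is regular as well, because $|G(w_2u_{1,n})|\le K^C$ on $\supp W_1$.

Let $Y=X_{\theta'}$, where $\theta'$ is real and has distance at least $\rho$ from $\Gamma$. By Lemma \ref{lem:kernel},
\[
G(w_2u_{1,n})(Y)=\sum_{\theta\in\Gamma}G(Y,X_\theta)u_{1,n}(X_\theta)+O(K^C\ell_2).
\]
Let $h(Y)=\Phi_1(Y,Y)$, which is regular. By \eqref{eq:res} and the symmetry of $(c_{nn'})$, there is a regular function $\tilde h$ such that, for these $Y$,
\begin{equation}\label{eq:Phi2}
\Phi_2(Y,Y)=h(Y)-2\epsilon_2\Big(\sum_{\theta\in\Gamma}G(Y,X_\theta)\Phi_1(X_\theta,Y)+\tilde h(Y)\Big)+O(K^C\epsilon_2\ell_2).
\end{equation}
We now suppose that the lemma is false.

\emph{Step 2: The function $h$ is small.}
Let $A=\epsilon_2+\sup_{\Sigma_{x_0}}|h|$. Since $h$ is regular and $A\ge e^{-K}$, the three lines theorem gives $|h|\le2A$ for $|\im\theta|\le K^{-4}$. Hence $|\nabla_\theta h|\le CK^4A$ on $\Sigma_{x_0}$. By \eqref{eq:Phi2} and our assumption, $|h|\le K^C\epsilon_2$ at all points at which \eqref{eq:Phi2} holds. Every point of the torus lies within $2\rho$ of such a point. Thus $A\le K^C\epsilon_2+CK^{-1}A$, and we conclude that
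\begin{equation}\label{eq:h}
|h|\le K^C\epsilon_2\qquad\text{for }|\im\theta|\le K^{-4}.
\end{equation}

\emph{Step 3: Separation of the singular term.}
Let $\theta^0$ and $v$ be as in Lemma \ref{lem:1}, and put $Y_\tau=X_{\theta^0+\tau v}$. For real $\tau$,
\[
|1-Y_\tau\cdot\overline{X_{\theta^0}}|^2=\big|1-(1-\mu)e^{i\tau v_1}-\mu e^{i\tau(v_1+v_2)}\big|^2=\tau^2\big((v_1+\mu v_2)^2+O(\tau)\big),
\]
and this expression extends to an entire function. Therefore $G(Y_\tau,X_{\theta^0})=G_*(\tau)/|\tau|$ for small real $\tau$, where $G_*$ is holomorphic and $|G_*|\asymp1$ in $|\tau|<c$. Let $f(\tau)=G_*(\tau)\Phi_1(X_{\theta^0},Y_\tau)$.

The other grid points have distance at least $cK^{-2}$ from $X_{\theta^0}$. By Lemma \ref{lem:kernel}, their terms in the sum in \eqref{eq:Phi2} are holomorphic and bounded by $K^C$ for $|\tau|<4\rho$. We divide \eqref{eq:Phi2} by $-2\epsilon_2$ and use \eqref{eq:h}. This gives a function $f_1$ such that $f$ and $f_1$ are holomorphic and bounded by $K^C$ in $|\tau|<4\rho$, and
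\[
\Big|\frac{f(\tau)}{|\tau|}+f_1(\tau)\Big|\le K^C\ell_2\qquad\text{for real }\tau\text{ with }\rho\le|\tau|\le2\rho .
\]
Thus $f+\tau f_1$ is $O(K^C\ell_2)$ on $[\rho,2\rho]$, and $f-\tau f_1$ is $O(K^C\ell_2)$ on $[-2\rho,-\rho]$. By \eqref{eq:two}, both functions are $O(K^C\ell_2^\vartheta)$ on the disc $|\tau|\le2\rho$. Adding them gives $|f(\rho)|\le K^C\ell_2^\vartheta$. By Lemma \ref{lem:1}, however, $|f(\rho)|\ge c\epsilon_1^2$. This is a contradiction for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We argue by duality. To a complex symmetric matrix $\mathbf c=(c_{nn'})$ we associate the continuous function
\[
I\mathbf c(Y)=\int\varphi_{Y,\ell_3}\sum_{n,n'\in\cB}c_{nn'}u_nu_{n'}\,dX,\qquad Y\in\Sigma_{x_0}.
\]
By Lemma \ref{lem:kernel}, the functions $u_n=\tilde e_n-G(W_2u_n)$ have $C^{0,1/5}$ norm at most $K^C$ in $\mathcal S$. Hence Lemma \ref{lem:2} implies that
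\[
\|I\mathbf c\|_\infty\ge(\epsilon_2\ell_2-K^C\ell_3^{1/5})\max|c_{nn'}|\ge\tfrac12\epsilon_2\ell_2\max|c_{nn'}| .
\]
The functional $I\mathbf c\mapsto\sum c_{nn'}E_{nn'}$ is therefore well defined, with norm at most $K^C(\epsilon_2\ell_2)^{-1}\max|E_{nn'}|$. By the Hahn--Banach and Riesz theorems, it is represented by a complex measure $\mathfrak m$ on $\Sigma_{x_0}$ of the same norm.

Let $\kappa=\int\varphi_{Y,\ell_3}\,d\mathfrak m(Y)\in C_c^\infty(\mathcal S)$. Since $E$ is symmetric, $\int\kappa u_nu_{n'}\,dX=E_{nn'}$. The bound $\|\kappa\|_{C^m}\le C_m\ell_3^{-m-3}\|\mathfrak m\|$ gives the claimed estimate. Finally, $u_{-n}=\overline{u_n}$ and $E_{-n,-n'}=\overline{E_{nn'}}$, so that $\overline\kappa$ satisfies the same equations. We may thus replace $\kappa$ by its real part.
\end{proof}

\section{The Iteration -- Resolution of the Questions (Q1) and (Q2)}\label{sec:iter}

We first match the data on the sphere. At each step the same potential $b$ is added to both sides, and the correction $\kappa$ is added to one of them.

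\begin{prop}\label{prop:sphere}
Let $m\in\N$ and $\varepsilon>0$. There are $\varepsilon'>0$ and a potential $b_\infty$ supported in $D_{1/2}$ with the following property. For every potential $p$ supported in $D_0$ with $\|p\|_\infty\le\varepsilon'$, there is a potential $q$ supported in $D_{1/2}$ such that
\[
q=p\ \text{ on }D_0,\qquad\|q-p\|_{C^m}\le\varepsilon,\qquad\|T_q-T_{b_\infty}\|_{1/2}=0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Set-up.}
For $k\ge k_0$ we set
\[
K_k=2^k,\qquad\delta_k=(\log K_k)^{-2},\qquad\mathcal E_k=\exp(-K_k^{0.999}),\qquad r_{k_0}=0,\quad r_{k+1}=r_k+4\delta_k .
\]
Here $k_0$ is large, and in particular $r_k\le\frac12$ for all $k$. We construct potentials $q_k$ and $b_k$, supported in $D_{r_k}$ and bounded by $\frac14$, such that $b_k$ does not depend on $p$ and
\begin{equation}\label{eq:ind}
\|T_{q_k}-T_{b_k}\|_{r_k}\le\mathcal E_k .
\end{equation}
We start with $q_{k_0}=p$ and $b_{k_0}=0$. Since $\|T_p\|_0\le2\|p\|_{L^1}$, the bound \eqref{eq:ind} holds for $k=k_0$ if $\varepsilon'\le\frac18$ is small in terms of $k_0$.

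Suppose that $q_k$ and $b_k$ are given. We apply Proposition \ref{prop:key} with $K=K_k$, $r=r_k$ and the potential $b_k$, and use the associated $\delta$, $r'$, $\mathcal S$, $\tilde e_n$, $b$ and $u_n$.

\emph{Step 2: Adding a common potential.}
For real $v\in C_c^\infty(\mathcal S)$ with $|v|\le\frac14$ and $n,n'\in\Z^2$, let
\[
E^v_{nn'}=(T_{q_k+v}-T_{b_k+v})(\tilde e_n,\tilde e_{n'}).
\]
We have $R_{q_k+v}\tilde e_n=R_{q_k}f$ and $R_{b_k+v}\tilde e_{n'}=R_{b_k}f'$, where
\[
f=\tilde e_n-G(vR_{q_k+v}\tilde e_n),\qquad f'=\tilde e_{n'}-G(vR_{b_k+v}\tilde e_{n'}).
\]
These two functions are free near $D_{r_k+\delta}$. On this set they are bounded by $2$ and depend on $v$ in a Lipschitz way in the supremum norm. Applying Lemma \ref{lem:T}(i) twice gives $E^v_{nn'}=(T_{q_k}-T_{b_k})(f,f')$. By Lemma \ref{lem:T}(ii) and \eqref{eq:ind},
\begin{equation}\label{eq:Ev}
|E^v_{nn'}|\le C\delta^{-8}\mathcal E_k,\qquad|E^v_{nn'}-E^{\tilde v}_{nn'}|\le C\delta^{-8}\mathcal E_k\|v-\tilde v\|_\infty .
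\end{equation}

\emph{Step 3: The correction.}
The matrix $(-E^b_{nn'})_{n,n'\in\cB}$ has the symmetries required in Proposition \ref{prop:key}, since the forms are symmetric and the potentials are real. Let $\kappa$ be the corresponding function. By \eqref{eq:Ev}, for every $l\ge0$,
\begin{equation}\label{eq:kappa}
\|\kappa\|_{C^l}\le C_l\,\delta^{-8}e^{(l+1)K^{0.997}}\mathcal E_k\le C_l'/K .
\end{equation}
We set
\[
b_{k+1}=b_k+b,\qquad q_{k+1}=q_k+b+\kappa .
\]
The increments are bounded by $C2^{-k}$, so that all these potentials stay bounded by $\frac14$ if $k_0$ is large. By Lemma \ref{lem:T}(i),
\begin{equation}\label{eq:new}
(T_{q_{k+1}}-T_{b_{k+1}})(\tilde e_n,\tilde e_{n'})=E^{b+\kappa}_{nn'}+\int\kappa\,(R_{b_{k+1}+\kappa}\tilde e_n)\,u_{n'}\,dX .
\end{equation}

Let first $n,n'\in\cB$. Then $E^b_{nn'}+\int\kappa u_nu_{n'}\,dX=0$. By \eqref{eq:res}, \eqref{eq:Ev} and \eqref{eq:kappa}, the modulus of \eqref{eq:new} is at most
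\[
C\delta^{-8}\mathcal E_k\|\kappa\|_\infty+C\|\kappa\|_\infty^2\le e^{3K^{0.997}}\mathcal E_k^2\le\mathcal E_{k+1},
\]
where we used that $2^{0.999}<2$.

For arbitrary $n,n'$, the modulus of \eqref{eq:new} is at most one. Since $r'+\delta\le r_{k+1}$, we always have $\phi_n(r')\le\phi_n(r_{k+1})$. If $n\notin\cB$, then \eqref{eq:phi} gives
\[
\frac{\phi_n(r')}{\phi_n(r_{k+1})}\le2e^{-cK/(\log K)^4}\le\mathcal E_{k+1}.
\]
Together, these bounds prove \eqref{eq:ind} for $k+1$.

\emph{Step 4: Conclusion.}
The increments have $C^l$ norm at most $C_l2^{-k}$ for every $l$, and they vanish on $D_0$. Hence $q_k\to q$ and $b_k\to b_\infty$ in $C^\infty(\Sp)$. The limits are supported in $D_{1/2}$, we have $q=p$ on $D_0$, and $\|q-p\|_{C^m}\le\varepsilon$ if $k_0$ is large. For fixed $n,n'$, the number $T_q(e_n,e_{n'})$ depends continuously on $q$ in the supremum norm. By \eqref{eq:ind},
\[
|(T_{q_k}-T_{b_k})(e_n,e_{n'})|\le\mathcal E_k\,\phi_n(1)\phi_{n'}(1)\to0 .
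\]
Therefore $\|T_q-T_{b_\infty}\|_{1/2}=0$.
\end{proof}

It remains to return to the Heisenberg group.

\begin{proof}[Proof of Theorem \ref{thm:pot}]
Left translations and the dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$ preserve $\cL$ up to a constant factor. We may thus assume that $\Omega$ contains the compact set $\mathcal C^{-1}(D_1)$. Let $U$ be the interior of $\mathcal C^{-1}(D_0)$. For a potential $q$ supported in $D_{1/2}$ we put $q^\sharp=4J^2\,q\circ\mathcal C\in C_c^\infty(\Omega)$. By \eqref{eq:Cayley}, $J\,u\circ\mathcal C$ is annihilated by $-\cL+q^\sharp$ in $\Omega$ if and only if $(P+q)u=0$ in $\mathcal C(\Omega)$.

Given $p$, we write $p=\tilde p^\sharp$, apply Proposition \ref{prop:sphere} to $\tilde p$, and set $q_p=q^\sharp$. The correspondence $q\mapsto q^\sharp$ changes $C^m$ norms only by bounded factors. After decreasing the constants $\varepsilon$ and $\varepsilon'$ in Proposition \ref{prop:sphere}, we obtain (i). We also obtain (ii), by the Poincar\'e inequality on $S_0^{1,2}(\Omega)$.

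Let $p,p'$ be two admissible functions. By Lemma \ref{lem:T}(iii), the following holds:
\begin{equation}\label{eq:transfer}
\text{if }(-\cL+q_p)u=0\text{ in }\Omega,\text{ then }(-\cL+q_{p'})(u+\psi)=0\text{ in }\Omega\text{ for some }\psi\in C_c^\infty(\Omega).
\end{equation}
For $u\in S^{1,2}(\Omega)$, the solutions $u$ and $u+\psi$ have the same boundary data $f$. Let $\chi\in C_c^\infty(\Omega)$ be equal to one near the supports of $q_p$, $q_{p'}$ and $\psi$. For $g\in S^{1,2}(\Omega)$, the function $(1-\chi)g$ represents the same boundary data as $g$. Hence
\[
\langle\Lambda_{q_p}f,g\rangle=\int_\Omega\nabla_Hu\cdot\nabla_H\big((1-\chi)g\big)=\langle\Lambda_{q_{p'}}f,g\rangle ,
\]
which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
The previous proof provides real potentials $q_1\ne q_2$ in $C_c^\infty(\Omega)$ which are arbitrarily small in $C^m$ and are related by \eqref{eq:transfer}. Let $\mathcal N$ be convolution with the fundamental solution of $-\cL$, which is real and locally integrable \cite{F73}. This operator commutes with the right-invariant vector fields. If $B\supset\overline\Omega$ is a ball, the map $h\mapsto\mathcal N(q_jh)$ thus has small norm on $C^m(\overline B)$. The equations
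\[
h_j=1-\mathcal N(q_jh_j)
\]
therefore have unique solutions in $C^m(\overline B)$. These are real and close to one. They solve $(-\cL+q_j)h_j=0$ in $B$ and are smooth there.

By \eqref{eq:transfer}, there is $\psi\in C_c^\infty(\Omega)$ with $(-\cL+q_2)(h_1+\psi)=0$. Since $\psi=\mathcal N(-\cL\psi)$, the function $h_1+\psi$ satisfies the integral equation for $h_2$. Thus $h_2=h_1+\psi$. We set $\gamma_j=h_j^2$. Then $\gamma_1-\gamma_2\in C_c^\infty(\Omega)$, and $\gamma_1\ne\gamma_2$ because $q_j=\cL h_j/h_j$.

Finally, we have the Liouville identity
\[
\nabla_H\cdot(\gamma_j\nabla_Hu)=h_j(\cL-q_j)(h_ju).
\]
Together with \eqref{eq:transfer}, it shows that every solution for $\gamma_1$ differs from a solution for $\gamma_2$ by an element of $C_c^\infty(\Omega)$. The cut-off argument of the previous proof gives $\Lambda^{\rm c}_{\gamma_1}=\Lambda^{\rm c}_{\gamma_2}$.
\end{proof}

\end{document}
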